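\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Soliton resolution above the ground state]{Soliton Resolution Slightly Above the Ground State for the Radial Energy-Critical NLS in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the soliton resolution conjecture for radial solutions of the focusing energy-critical Schr\"odinger equation on $\R^3$ whose energy is at most slightly larger than that of the ground state $W$. Every such forward-global solution either scatters or is asymptotic in $\dot H^1$ to a modulated ground state plus a free wave. No a priori bound and no finite mass is assumed. We also prove that $W$ is the universal profile of small radial type II blow-up, which is the Schr\"odinger counterpart of a theorem of Duyckaerts, Kenig and Merle. Both results follow from a gap theorem for bounded radial solutions with radiation of arbitrary size: the energy that is not radiated is $0$, or $E(W)$, or at least $E(W)+\eta_0$.
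\end{abstract}

\maketitle

\section{Introduction}

This paper concerns radial solutions of the focusing quintic equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\Delta u+|u|^4u=0,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
Each $u_0\in\dot H^1(\R^3)$ generates a unique maximal forward solution $u\in C([0,T);\dot H^1)$ which lies in $L^{10}_{t,x}$ on compact time intervals; see \cite{KM}. The energy
\[
E(u)=\tfrac12\int|\nabla u|^2\,dx-\tfrac16\int|u|^6\,dx
\]
is conserved and is invariant under the scaling of the equation. We say that $u$ \emph{scatters} if $T=\infty$ and $u(t)-e^{it\Delta}u_+\to0$ in $\dot H^1$ for some $u_+$. We call $u$ \emph{bounded} if $\sup_{[0,T)}\|\nabla u(t)\|_{L^2}<\infty$. A bounded solution with $T<\infty$ is a \emph{type II} blow-up solution.

The ground state $W(x)=(1+|x|^2/3)^{-1/2}$ solves $\Delta W+W^5=0$. Its radial orbit is
\[
\mathcal W=\{W_{\theta,\lambda}:\theta\in\R,\ \lambda>0\},\qquad
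W_{\theta,\lambda}(x)=e^{i\theta}\lambda^{-1/2}W(x/\lambda).
\]
The soliton resolution conjecture predicts that every global or type II radial solution splits asymptotically into finitely many elements of $\mathcal W$ and a radiation term. For the radial energy-critical wave equation, Duyckaerts, Kenig and Merle first proved this for small type II blow-up \cite{DKM1}; the full statement is in \cite{DKM2,JL}. These proofs use finite speed of propagation, together with exterior energy estimates or a virial identity that controls $\partial_tu$. None of these tools is available for \eqref{NLS}. We summarize what is known.

\begin{theorem}[Known results for radial data]\label{known}\
\begin{enumerate}
\item[(i)] \textup{(\cite{KM}, \cite[Theorem 1.3]{MMYZZ})} Let $E(u_0)<E(W)$. If $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}$, then $u$ scatters. Otherwise $T<\infty$.
\item[(ii)] \textup{(\cite{DM,MMYZZ})} If $E(u_0)=E(W)$ and $T=\infty$, then $u$ scatters or converges to an element of $\mathcal W$.
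\item[(iii)] \textup{(\cite{NR})} If $u_0\in H^1$ and $E(u_0)<E(W)+\epsilon^2$ with $\epsilon$ small, then $u$ scatters, or $T<\infty$, or $u(t)$ stays within $O(\epsilon)$ of $\mathcal W$ for all large $t$.
\end{enumerate}
\end{theorem}

Non-radial results below and at the threshold were obtained recently in \cite{SZ,CH,CW}. Above the threshold, the theorem of Nakanishi and Roy in (iii) does not describe the solutions that remain near $\mathcal W$. For instance, it allows $W$ to carry a small localized oscillation forever. Such solutions need not converge. Ortoleva and Perelman \cite{OP} constructed global ones whose scale is a power of $t$, and Schmid \cite{Sch} constructed solutions that concentrate $W$ in finite time.

Our first two theorems show that the decomposition seen in these examples is the only alternative to scattering.

\begin{theorem}[Soliton resolution for global solutions]\label{thm:global}
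There is $\eta_0>0$ with the following property. Let $u$ be a radial solution with $T=\infty$ and $E(u)<E(W)+\eta_0$. Then either $u$ scatters, or there are $u_+\in\dot H^1$ and functions $\theta(t)$ and $\lambda(t)=o(\sqrt t)$ such that
\begin{equation}\label{res1}
u(t)-W_{\theta(t),\lambda(t)}-e^{it\Delta}u_+\to0\quad\text{in }\dot H^1\text{ as }t\to\infty .
\end{equation}
\end{theorem}

\begin{theorem}[Universality of small type II blow-up]\label{thm:blowup}
There is $\eta_0>0$ with the following property. Let $u$ be a radial solution with $T<\infty$ and
$\limsup_{t\to T}\|\nabla u(t)\|_{L^2}^2<\|\nabla W\|_{L^2}^2+\eta_0$. Then there are $u^*\in\dot H^1$ and functions $\theta(t)$ and $\lambda(t)=o(\sqrt{T-t})$ such that
\begin{equation}\label{res2}
u(t)-W_{\theta(t),\lambda(t)}\to u^*\quad\text{in }\dot H^1\text{ as }t\to T .
\end{equation}
\end{theorem}

Both follow from a statement in which the radiation may be large. In Section \ref{sec:rad} we show that every bounded radial solution has a weak limit: $e^{-it\Delta}u(t)\rightharpoonup u_+$ if $T=\infty$, and $u(t)\rightharpoonup u^*$ if $T<\infty$. Define the \emph{non-radiated energy} by
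\[
E_*=E(u)-\tfrac12\|\nabla u_+\|_{L^2}^2\quad(T=\infty),\qquad E_*=E(u)-E(u^*)\quad(T<\infty).
\]

\begin{theorem}[Energy gap]\label{thm:gap}
There is an absolute constant $\eta_0>0$ such that every bounded radial solution with $E_*<E(W)+\eta_0$ satisfies one of the following.
\begin{enumerate}
\item[(i)] $E_*=0$ and $u$ scatters.
\item[(ii)] $E_*=E(W)$, and \eqref{res1} or \eqref{res2} holds, with the stated bound on $\lambda$, according as $T=\infty$ or $T<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The convergence holds for all times, not only along a sequence. To our knowledge, these are the first resolution theorems for \eqref{NLS} that cover a range of energies above $E(W)$. The constant $\eta_0$ is not explicit. We do not treat several bubbles, non-radial data or other dimensions.
\end{remark}

\subsection*{Outline of the proof}
Our starting point is the method of Ma, Miao, Yang, Zhang and Zheng \cite{MMYZZ}, which builds on Merle and Rapha\"el \cite{MR}. It localizes the virial identity in $\dot H^1$ by means of the exterior Hardy mass $\int_{|x|\gtrsim\rho}|u|^2|x|^{-2}$. The square root of this quantity changes by at most $C\rho^{-2}\int\|\nabla u\|_{L^2}\,dt$, so $\rho$ can be chosen from a time integral along the solution. In \cite{MMYZZ} this yields blow-up and a no-return lemma at energies $E\le E(W)$.

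We apply the method to $w=u-v$, where $v$ is the radiation. Combined with a splitting into incoming and outgoing waves, as in \cite{Enss,Tao}, it confines $w$ to a parabolic region. It then shows that the virial functional $K(w)$ has time averages tending to zero. An extension of the no-return lemma \cite[Lemma 5.3]{MMYZZ} traps $w$ near $\mathcal W$.

The main step is to remove the remaining perturbation $\eps$ of the ground state. Up to localized terms, $K(w)$ equals $\|\nabla\eps\|_{L^2}^2-c\lambda^2\dot\theta$. The second term is of \emph{first} order in $\eps$. We show that its average is nevertheless smaller than quadratic. To do so we read off the phase and the scale from the tail of $W$ at many dyadic radii and compare consecutive readings. Truncated resonances have been used in modulation theory before, for example in \cite{GNT,JL}. The localized terms are handled by linearization and compactness, in the manner of Martel and Merle \cite{MM}, and by the RAGE theorem. This requires that the linearized operator have no radial embedded eigenvalues. We prove this by a positivity argument in the spirit of the work of Li and Yang \cite{LY} on the cubic equation.

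\subsection*{Organization of the paper}
Section \ref{sec:pre} contains the preliminary estimates. Section \ref{sec:rad} extracts the radiation, and Section \ref{sec:nr} proves the no-return property. Section \ref{sec:near} studies the dynamics near $\mathcal W$, and Section \ref{sec:proofs} proves the theorems. Embedded eigenvalues are excluded in Appendix \ref{app}.

\section{Preliminaries and localized virial estimates}\label{sec:pre}

\subsection{Notation and variational estimates}
All functions on $\R^3$ are radial, and $r=|x|$. Implicit constants are absolute unless a subscript indicates otherwise. We write $(f,g)=\int fg\,dx$ and
\[
\|f\|=\|\nabla f\|_{L^2},\qquad \|f\|_{>\rho}=\|\nabla f\|_{L^2(r>\rho)},\qquad
\|f\|_{\loc}=\|(1+r)^{-5/4}f\|_{L^2}.
\]
By Hardy's inequality and Rellich's theorem, weak convergence in $\dot H^1$ implies convergence in $\|\cdot\|_\loc$. Integrating $\partial_r(r|f|^2)$ gives
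\begin{equation}\label{radial}
\|f/r\|_{L^2(r>\rho)}\le2\|f\|_{>\rho},\qquad
\sup_{r\ge\rho}r|f|^2\lesssim\|f/r\|_{L^2(r>\rho)}\|f\|_{>\rho}.
\end{equation}
The virial functional is
\begin{equation}\label{K}
K(f)=\|f\|^2-\|f\|_{L^6}^6=6E(f)-2\|f\|^2 .
\end{equation}
We fix a smooth nonincreasing $\psi$ on $\R$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$, and put $\chi(r)=1-\psi(2r)$.

Let $\Lambda=\frac12+r\partial_r$, $L_+=-\Delta-5W^4$, $L_-=-\Delta-W^4$ and $z=\frac{3-r^2}{3+r^2}$. Then $\Lambda W=\frac z2W$ and $W^3=\frac12W+\Lambda W$. Moreover,
\begin{equation}\label{alg}
L_-W=L_+(zW)=0,\qquad L_+W=-4W^5,\qquad L_+W^3=-2W^5 .
\end{equation}
For $\eps=a+ib$ set
\[
\mathcal L\eps=L_-b-iL_+a,\qquad Q(\eps)=\tfrac12(L_+a,a)+\tfrac12(L_-b,b).
\]
Then $E(W+\eps)=E(W)+Q(\eps)+O(\|\eps\|^3)$ for small $\eps$. We write $Q(\cdot,\cdot)$ for the associated bilinear form. The space $\mathcal N=\operatorname{span}_\R\{\Lambda W,iW\}$ lies in the kernel of $\mathcal L$ and of this form.

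We quote three facts. Part (i) is the sharp Sobolev inequality with compactness of optimizing sequences \cite{Lions}. Parts (ii) and (iii) are in \cite[Sections 3 and 5]{DM}. Orthogonality refers to the real $\dot H^1$ inner product.

\begin{lemma}\label{facts}\
\begin{enumerate}
\item[(i)] $\|f\|_{L^6}^6\le\|W\|^{-4}\|f\|^6$, and $\|W\|^2=3E(W)$. If $E(f_n)\to E(W)$ and $K(f_n)\to0$, then $\dist_{\dot H^1}(f_n,\mathcal W)\to0$.
\item[(ii)] $Q(f)\gtrsim\|f\|^2$ if $f$ is orthogonal to $W$ and to $\mathcal N$.
\item[(iii)] There are $e_0>0$ and Schwartz functions $\mathcal Y_\pm$ with $\mathcal L\mathcal Y_\pm=\pm e_0\mathcal Y_\pm$ such that $Q(f)\gtrsim\|f\|^2$ if $f$ is orthogonal to $\mathcal N$ and $Q(f,\mathcal Y_\pm)=0$.
\end{enumerate}
\end{lemma}

By an \emph{approximate solution} on an interval $J$ we mean $w\in C(J;\dot H^1)$ such that
\begin{equation}\label{approx}
i\partial_tw+\Delta w+|w|^4w=G,\qquad
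\gamma(t):=\|rG(t)\|_{L^2}+\|r^2\nabla G(t)\|_{L^2},
\end{equation}
where $G\in C(J;\dot H^{-1})$ and $\gamma$ is locally bounded. By \eqref{radial}, $\|G\|_{\dot H^{-1}}\lesssim\gamma$, and
\begin{equation}\label{short}
\|r|f|^4f\|_{L^2}+\|r^2\nabla(|f|^4f)\|_{L^2}\lesssim\|f\|^5 .
\end{equation}

\subsection{Modulation estimates}
We have $(\Lambda W,W^3)=-\frac14(W,W^3)\ne0$. By the implicit function theorem, every $f$ close enough to $\mathcal W$ has a unique decomposition, with $\theta$ defined modulo $2\pi$,
\begin{equation}\label{decomp}
f=e^{i\theta}\lambda^{-1/2}(W+\eps)(\cdot/\lambda),\qquad(\eps,W^3)=0,\qquad\|\eps\|\sim\dist(f,\mathcal W).
\end{equation}
We write $\eps=a+ib$ and $\alpha=(a,W^5)$. Expanding \eqref{K} gives
\begin{equation}\label{Kexp}
K(f)=-4\alpha+\|\eps\|^2+O(\|\eps\|_\loc^2+\|\eps\|^6).
\end{equation}

\begin{lemma}\label{static}
If $|K(f)|+|E(f)-E(W)|$ is small enough, then \eqref{decomp} applies and
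$\|\eps\|\lesssim|K(f)|+|E(f)-E(W)|^{1/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{facts}(i), $\eps$ is defined and small. Write $\eps=\beta W+n+g$, with $n\in\mathcal N$ and $g$ as in Lemma \ref{facts}(ii). Then $|\beta|\sim|\alpha|$ and $Q(\eps)=\beta^2Q(W)+Q(g)$. The condition $(\eps,W^3)=0$ gives $\|n\|\lesssim|\beta|+\|g\|$. Hence
\[
\|\eps\|^2\lesssim\alpha^2+|E(f)-E(W)|+\|\eps\|^3,
\]
and \eqref{Kexp} finishes the proof.
\end{proof}

\begin{lemma}\label{dynamic}
Let $w$ be an approximate solution that stays close enough to $\mathcal W$, and define $s$ by $ds/dt=\lambda^{-2}$. Then $\theta,\lambda,\alpha$ are $C^1$, and
\begin{gather}
|\theta_s|+|\lambda_s/\lambda|+|\alpha_s|\lesssim\|\eps\|_\loc+\|\eps\|^5+\gamma,\label{mod}\\
K(w)=\|\eps\|^2-2(W,W^3)\,\lambda^2\dot\theta+O(\|\eps\|_\loc^2+\|\eps\|^5+\gamma).\label{Ktheta}
\end{gather}
\end{lemma}

\begin{proof}
The regularity follows from $\partial_tw\in C(J;\dot H^{-1})$. The equation for $\eps$ is
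\begin{equation}\label{epseq}
\eps_s=\mathcal L\eps+\Bigl(\frac{\lambda_s}\lambda\Lambda-i\theta_s\Bigr)(W+\eps)+iR(\eps)-i\widetilde G,
\end{equation}
where $|R(\eps)|\lesssim W^3|\eps|^2+|\eps|^5$ and $\|\widetilde G\|_{\dot H^{-1}}\lesssim\gamma$. If $\zeta=O((1+r)^{-3})$, then $|(\eps,\zeta)|\lesssim\|\eps\|_\loc$. Pairing \eqref{epseq} with $W^3$, and then with $W^5$, therefore gives \eqref{mod}. By \eqref{alg}, the imaginary part of the first pairing reads
\[
(W,W^3)\theta_s=2\alpha+O(\|\eps\|_\loc^2+\|\eps\|^5+\gamma).
\]
Inserting this into \eqref{Kexp} gives \eqref{Ktheta}.
\end{proof}

\subsection{Localized virial identities and the exterior Hardy mass}
Let $\phi_\rho(r)=r\psi(r/\rho)$, so that $\phi_\rho'\le1$, and let $d_\rho=\phi_\rho'+2\phi_\rho/r$. Define
\[
M_\rho(f)=\Im\int\phi_\rho\,\bar f\,\partial_rf\,dx,\qquad
H_\rho(f)=\int\chi(r/\rho)^2\frac{|f|^2}{r^2}\,dx,
\]
\[
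F_\rho(f)=2\int(\phi_\rho'-1)|\partial_rf|^2-\frac12\int(\Delta d_\rho)|f|^2+\frac23\int(3-d_\rho)|f|^6 .
\]
The next lemma is a version of \cite[Lemmas 2.10--2.12 and 4.1]{MMYZZ} with a source term.

\begin{lemma}\label{virial}
Every approximate solution satisfies, for $t'<t$,
\begin{gather}
\frac d{dt}M_\rho(w)=2K(w)+F_\rho(w)+O(\gamma\|w\|),\label{vir}\\
\bigl|H_\rho(w(t))^{1/2}-H_\rho(w(t'))^{1/2}\bigr|\lesssim\rho^{-2}\int_{t'}^t(\|w\|+\gamma).\label{flux}
\end{gather}
For every $f\in\dot H^1$,
\begin{equation}\label{Fgen}
|F_\rho(f)|\lesssim\|f\|_{>\rho}^2+\|f\|_{>\rho}^6,\qquad
F_\rho(f)\le C\bigl(H_\rho(f)+H_\rho(f)^2\|f\|^2\bigr).
\end{equation}
If $f$ is as in \eqref{decomp}, then
\begin{equation}\label{Fnear}
|F_\rho(f)|\lesssim\|\eps\|\bigl(\|\eps\|+H_\rho(f)^{1/2}\bigr),\qquad
|M_\rho(f)|\lesssim\lambda^{1/2}\rho^{3/2}\|\eps\|+\rho^2\|\eps\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
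For $G=0$, \eqref{vir} is the usual localized virial identity, justified by mollification. The source adds $2\Re\int\bar G(\phi_\rho\partial_r+\frac12d_\rho)w=O(\gamma\|w\|)$. Next, with $\omega_\rho=\chi(r/\rho)^2r^{-2}$,
\[
\frac d{dt}H_\rho(w)=2\Im\int\bar w\,\nabla\omega_\rho\cdot\nabla w+2\Im\int\omega_\rho G\bar w .
\]
Since $|\nabla\omega_\rho|+\omega_\rho/r\lesssim\rho^{-2}\omega_\rho^{1/2}$, the right side is $O(\rho^{-2}H_\rho^{1/2}(\|w\|+\gamma))$. This gives \eqref{flux}.

The coefficients in $F_\rho$ vanish for $r<\rho$, and $|\Delta d_\rho|\lesssim r^{-2}$. Thus \eqref{Fgen} follows from \eqref{radial} and $\phi'_\rho\le1$.

Finally, $M_\rho$ vanishes on $\mathcal W$, and so does $F_\rho$, by \eqref{vir} for a stationary solution. Expand both about $W_{\theta,\lambda}$. Since $|\nabla W|+rW^5\lesssim W/r$, the linear part of $F_\rho$ is at most
\[
C\|\eps\|\,\|W_{\theta,\lambda}/r\|_{L^2(r>\rho)}\lesssim\|\eps\|\bigl(H_\rho(f)^{1/2}+\|\eps\|\bigr).
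\]
The linear part of $M_\rho$ is at most $C\|\eps\|\,\|rW_{\theta,\lambda}\|_{L^2(r<2\rho)}\lesssim\lambda^{1/2}\rho^{3/2}\|\eps\|$. The remaining terms are $O(\|\eps\|^2)$ and $O(\rho^2\|\eps\|^2)$, respectively.
\end{proof}

\section{The radiation term}\label{sec:rad}

For $f\in\dot H^1$ let $Df$ be the even extension of $\partial_r(rf)$ to $\R$. The map $D:\dot H^1\to L^2(\R)$ is a multiple of an isometry, and it intertwines $e^{it\Delta}$ with $S(t):=e^{it\partial_x^2}$. We have
\[
\|f\|_{>\rho}^2=4\pi\bigl(\|Df\|_{L^2(\rho,\infty)}^2+\rho|f(\rho)|^2\bigr).
\]
Together with \eqref{radial}, this gives
\begin{equation}\label{equiv}
\|f\|_{>\rho}^2\lesssim\|Df\|_{L^2(\rho,\infty)}^2+H_\rho(f)\lesssim\|f\|_{>\rho/2}^2 .
\end{equation}
Given $k_0>0$, write $1=P_0+P_++P_-$ on $L^2(\R)$, where $P_0$ has symbol $\psi(|\xi|/k_0)$ and $P_\pm$ has symbol $1-\psi(\pm\xi/k_0)$. We denote the Hermitian product of $L^2(\R)$ by $\langle\cdot,\cdot\rangle$.

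\begin{lemma}[Exterior propagation]\label{prop}
Let $w$ be an approximate solution on $J$ with $\|w\|+\gamma\le N$, and let $h=Dw$. Let $L=k_0\rho\ge1$, and let $\varphi$ be supported in $[\rho,\infty)$ with $\|\varphi\|_{L^2}\le1$. Let $t,t'\in J$, and assume one of the following:
\[
P=P_+,\ t'\ge t;\qquad P=P_-,\ t'\le t;\qquad P=P_0,\ |t'-t|\le k_0^{-2}.
\]
Then
\[
\bigl|\langle h(t),P\varphi\rangle-\langle h(t'),S(t'-t)P\varphi\rangle\bigr|
+\|S(t'-t)P\varphi\|_{L^2(x<\rho/2)}\lesssim_NL^{-1}.
\]
\end{lemma}

\begin{proof}
By \eqref{approx} and \eqref{short}, $ih_t+h_{xx}=g$ on $x>0$, where $\|x^2g\|_{L^2(0,\infty)}\lesssim_N1$. Let $\tilde\chi(x)=\chi(2x/\rho)$. For a smooth free wave $\Phi(\sigma)$,
\begin{equation}\label{pairing}
\Bigl|\frac d{d\sigma}\langle h(t+\sigma),\tilde\chi\Phi(\sigma)\rangle\Bigr|
\lesssim_N\|x^{-2}\tilde\chi\Phi\|_{L^2}+\bigl\|\rho^{-2}|\Phi|+\rho^{-1}|\Phi_x|\bigr\|_{L^2(x<\rho/2)} .
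\end{equation}

Write $P_+=\sum_kP_k$, where $k\in\{k_0,2k_0,4k_0,\dots\}$ and the symbol of $P_k$ is a bump supported in $[k,4k]$. If $\sigma\ge0$ and $y\le k\sigma$, then $|y-2\sigma\xi|\gtrsim|y|+k\sigma$ on this support. In that region, integration by parts bounds the $j$th derivative of the kernel of $S(\sigma)P_k$ by $Ck^{1+j}(1+k|y|+k^2\sigma)^{-5}$. By Young's inequality, $\Phi_k=S(\sigma)P_k\varphi$ satisfies
\begin{equation}\label{kernel}
\|\partial_x^j\Phi_k(\sigma)\|_{L^2(x<(\rho+k\sigma)/2)}\lesssim k^j(k\rho+k^2\sigma)^{-3},\qquad j=0,1 .
\end{equation}
For $\Phi=\Phi_k$, the right side of \eqref{pairing} is thus at most a multiple of
\[
(\rho+k\sigma)^{-2}+k\rho^{-1}(k\rho+k^2\sigma)^{-3}.
\]
Its integral over $\sigma\ge0$ is $O((k\rho)^{-1})$. By \eqref{kernel}, removing $\tilde\chi$ costs no more. Summing over $k$ proves the first case. The second follows by time reversal and conjugation.

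For $|\sigma|\le k_0^{-2}$, the $j$th derivative of the kernel of $S(\sigma)P_0$ is at most $Ck_0^{1+j}(1+k_0|y|)^{-5}$. Hence $\|\partial_x^jS(\sigma)P_0\varphi\|_{L^2(x<\rho/2)}\lesssim k_0^jL^{-3}$, and the right side of \eqref{pairing} is $O(\rho^{-2})$. Integration proves the third case.
\end{proof}

Let $u$ be a bounded solution on $[0,T)$. Put $\tau(t)=t$ if $T=\infty$, and $\tau(t)=T-t$ otherwise. We denote by $\Av_t$ the time average over $J_t=[t,t+\tau(t)/2]$.

\begin{proposition}\label{rad}
The weak limit $u_+$, respectively $u^*$, exists. If $T=\infty$, let $v=e^{it\Delta}u_+$. If $T<\infty$, let $v$ solve \eqref{NLS} near $T$ with $v(T)=u^*$. Set $w=u-v$. Then, as $t\to T$ and for every $L\ge1$:
\begin{enumerate}
\item[(i)] $\limsup\|w(t)\|_{>L\sqrt{\tau}}\lesssim_uL^{-1}$;
\item[(ii)] $w$ is an approximate solution with $\gamma\to0$; moreover $E(w)\to E_*$ and $\|u\|^2=\|v\|^2+\|w\|^2+o(1)$;
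\item[(iii)] $\int_{r<L\sqrt\tau}|w|^2\,dx=o(\tau)$;
\item[(iv)] $\Av_tK(w)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $u$. If $T<\infty$, the weak limit exists because $\partial_tu$ is bounded in $\dot H^{-1}$. After a time translation we may then assume that $v$ is defined on $[0,T]$.

Let $T=\infty$, and let $\Phi(t)=S(t)\varphi$ with $\hat\varphi\in C_c^\infty((2k_0,\infty))$ for some $k_0>0$. Then $\|\Phi(t)\|_{L^2(x<k_0t)}\to0$ and $P_+\Phi=\Phi$. Apply Lemma \ref{prop} to $u$, with $\rho=k_0t$ and test function $\mathbf 1_{x\ge\rho}\Phi(t)$. It shows that $\langle Du(t),\Phi(t)\rangle$ is Cauchy as $t\to\infty$. Such $\varphi$ and their reflections span a dense subspace, and $Du$ is even. Hence $e^{-it\Delta}u(t)$ converges weakly.

In both cases $w$ is an approximate solution, and $\|w\|+\gamma$ is bounded by \eqref{short}.

(i) Let $h=Dw$, $\rho=L\sqrt{\tau(t)}$ and $k_0=\tau(t)^{-1/2}$. Take $\varphi$ as in Lemma \ref{prop}.

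If $T<\infty$, send $P_+\varphi$ and $P_0\varphi$ to $t'\to T$. The pairings tend to zero because $h(t')\rightharpoonup0$. Send $P_-\varphi$ to $t'=0$. That pairing is at most $\|P_-h(0)\|_{L^2}$, which tends to zero as $t\to T$.

If $T=\infty$, send $P_+\varphi$ to $t'\to\infty$ and use $S(-t')h(t')\rightharpoonup0$. Send $P_-\varphi$ and $P_0\varphi$ to $t'=0$, where the pairings are at most $\|h(0)\|_{L^2(\rho/2,\infty)}+C/L$.

In both cases $\|h(t)\|_{L^2(\rho,\infty)}\le C/L+o(1)$. By \eqref{equiv} it remains to bound $H_\rho(w(t))$. If $T=\infty$, apply \eqref{flux} on $[0,t]$ and use $H_\rho(w(0))\to0$. If $T<\infty$, then \eqref{flux} gives $\sup_{t'}H_{\rho'}(w(t'))\to0$ as $\rho'\to\infty$. With $w(t')\rightharpoonup0$ and Rellich's theorem, this yields $H_\rho(w(t'))\to0$ as $t'\to T$. We then apply \eqref{flux} on $[t,T)$. Either way $H_\rho(w(t))^{1/2}\le CL^{-2}+o(1)$.

(ii) For $\Omega\subset\R^3$ let
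\[
[f]_\Omega=\|\nabla f\|_{L^2(\Omega)}+\|f/r\|_{L^2(\Omega)}+\|r^{1/2}f\|_{L^\infty(\Omega)}\lesssim\|f\| .
\]
By (i) and \eqref{radial}, $\limsup[w]_{\{r>L\sqrt\tau\}}\lesssim1/L$. On the other hand, $[v]_{\{r<L\sqrt\tau\}}\to0$. This follows by approximating $u^*$ or $u_+$ by Schwartz functions and, if $T=\infty$, using the dispersive estimate. When $T=\infty$ the same argument gives $\|v/r\|_{L^2}+\|r^{1/2}v\|_{L^\infty}\to0$.

The function $|w|^4w+|v|^4v-|u|^4u$ is a sum of quintic monomials $q=f_1\cdots f_5$. Each has a factor $w$ or $\bar w$ and a factor $v$ or $\bar v$, and satisfies
\[
\|rq\|_{L^2(\Omega)}+\|r^2\nabla q\|_{L^2(\Omega)}\lesssim\prod_j[f_j]_\Omega .
\]
This function is $G$ if $T<\infty$, and $G+|v|^4v$ if $T=\infty$. Splitting space at $r=L\sqrt\tau$ and letting $L\to\infty$ gives $\gamma\to0$. The same splitting shows that the mixed terms in $\|v+w\|^2$ and $\|v+w\|_{L^6}^6$ tend to zero. This proves (ii).

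(iii) With $\rho=L\sqrt{\tau(t)}$, let $m(t')=\int\psi(r/\rho)|w(t')|^2dx$. Then $|m'|\lesssim\|w\|_{>\rho}^2+\gamma$. Integrate over $[t,T)$ if $T<\infty$, and over $[0,t]$ otherwise. On these intervals $\rho\ge L\sqrt{\tau(t')}$. In the first case $m(t')\to0$ as $t'\to T$, and in the second $m(0)=o(\rho^2)$. Thus (i) and (ii) give
\[
\limsup_{t\to T}\frac1\tau\int_{r<L\sqrt\tau}|w|^2\,dx\lesssim L^{-2}.
\]
The left side is nondecreasing in $L$, so it vanishes.

(iv) Integrate \eqref{vir} over $J_t$ with $\rho=2L\sqrt{\tau(t)}$. By (iii),
\[
|M_\rho(w)|\lesssim\rho\|w\|_{L^2(r<2\rho)}=o(\tau)
\]
at both endpoints. By \eqref{Fgen} and (i), $\limsup|\Av_tK(w)|\lesssim L^{-2}$. Now let $L\to\infty$.
\end{proof}

\section{The no-return property}\label{sec:nr}

The next statement is a one-pass theorem in the sense of \cite{NR}. Its proof follows that of \cite[Lemma 5.3]{MMYZZ}, which treats $G=0$, $E=E(W)$ and $K<0$.

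\begin{proposition}\label{noreturn}
For every small enough $\delta>0$ there is $\kappa\in(0,\delta)$ with the following property. Let $w$ be an approximate solution on $[t_1,t_2]$ such that
\[
|E(w)-E(W)|+\gamma\le\kappa^2\quad\text{and}\quad|K(w)|\ge\kappa\quad\text{on }[t_1,t_2],
\]
and $|K(w(t_1))|=|K(w(t_2))|=\kappa$. Then $|K(w)|\le\delta$ on $[t_1,t_2]$.
\end{proposition}

\begin{proof}
Write $K=K(w(t))$; it has a constant sign. Suppose that $\max|K|>\delta$, and set
\[
\mathcal I=\int_{t_1}^{t_2}|K|\,dt,\qquad\rho^2=\kappa^{-7/6}\,\mathcal I .
\]
Below, $o(1)$ refers to $\kappa\to0$ with $\delta$ fixed, uniformly in $w$ and $t$.

\emph{Step 1: the endpoints.} When $|K|\le\delta$, Lemma \ref{static} and \eqref{Kexp} give $\|\eps\|\sim|\alpha|\sim|K|$. By \eqref{mod}, the time derivatives of $\lambda^2$ and $\lambda^2\alpha$ are then $O(|K|)$. Integrating from $t_1$ to the first time at which $|K|=\delta$, we get
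\[
\delta\lambda(t_1)^2\lesssim\kappa\lambda(t_1)^2+\mathcal I .
\]
The same holds at $t_2$. For $\kappa\ll\delta$ it follows that $\lambda(t_j)^2\lesssim\mathcal I/\delta$. Hence, by \eqref{Fnear},
\begin{gather}
|M_\rho(w(t_j))|\lesssim(\delta^{-1/4}\kappa^{1/8}+\kappa^{5/6})\,\mathcal I=o(1)\,\mathcal I,\label{ends}\\
\|w(t_j)\|_{>\rho/2}\lesssim\kappa+(\lambda(t_j)/\rho)^{1/2}=o(1).\label{ends2}
\end{gather}

\emph{Step 2: the exterior region.} By \eqref{K}, $\|w\|+\gamma\lesssim1+|K|\lesssim|K|/\kappa$. Therefore \eqref{flux} and \eqref{ends2} give
\[
H_\rho(w(t))^{1/2}\le o(1)+C\kappa^{1/6}=o(1)\qquad\text{on }[t_1,t_2].
\]
If $K>0$, then $\|w\|^2\le3E(w)\lesssim1$ by \eqref{K}. Apply Lemma \ref{prop} with $k_0=(t_2-t_1)^{-1/2}$. Since $t_2-t_1\le\mathcal I/\kappa$, we have $L\ge\kappa^{-1/12}$. Send $P_+\varphi$ and $P_0\varphi$ to $t_2$, and $P_-\varphi$ to $t_1$. By \eqref{ends2}, this gives $\|Dw(t)\|_{L^2(\rho,\infty)}=o(1)$. So in this case $\|w(t)\|_{>\rho}=o(1)$, by \eqref{equiv}.

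\emph{Step 3: the virial identity.} Where $|K|\le\delta$, \eqref{Fnear} gives
\[
|F_\rho|\lesssim(\delta+o(1))|K| .
\]
Where $K>\delta$, the first bound in \eqref{Fgen} gives $|F_\rho|=o(1)|K|$. Where $K<-\delta$, we have $\|w\|^2\lesssim|K|/\delta$, and the second bound gives $F_\rho\le o(1)|K|$. Finally $\gamma\|w\|\lesssim\kappa|K|$.

Take $\delta$ small, and then $\kappa$ small. By \eqref{vir}, $\frac d{dt}M_\rho(w)$ has the sign of $K$ and modulus at least $|K|$. Integration and \eqref{ends} yield $\mathcal I\le o(1)\mathcal I$, a contradiction.
\end{proof}

\section{Dynamics near the ground-state manifold}\label{sec:near}

In this section $u$ is a bounded solution, $w$ is as in Proposition \ref{rad}, and $w(t)$ is close to $\mathcal W$ for all $t$ near $T$. We decompose $w$ as in \eqref{decomp} and set
\[
\delta=\limsup_{t\to T}\|\eps(t)\|,\qquad\ell=\limsup_{t\to T}\Av_t\|\eps\|_\loc .
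\]
Our goal is the following statement.

\begin{proposition}\label{core}
There is an absolute constant $\delta_*>0$ such that $\delta\le\delta_*$ implies $\delta=0$.
\end{proposition}

We first note that, for small $\delta$,
\begin{equation}\label{scale}
\lambda(t)^2=o(\tau(t)).
\end{equation}
Indeed, $\|w\|_{>\lambda}\gtrsim1$, so Proposition \ref{rad}(i) gives $\lambda\lesssim_u\sqrt\tau$. Also $\int_{r<\lambda}|w|^2\gtrsim\lambda^2$, and Proposition \ref{rad}(iii) gives \eqref{scale}. In particular $s=\int\lambda^{-2}dt\to\infty$ as $t\to T$.

\subsection{The mean rotation of the phase}

\begin{lemma}\label{phase}
There is an absolute constant $B_*$ such that, if $\delta>0$ is small and $B_*\le B_0\le\delta^{-1}$, then
\[
\limsup_{t\to T}\bigl|\Av_t(\lambda^2\dot\theta)\bigr|\lesssim B_0^{1/2}\delta\ell+B_0^{-1/2}\delta^2 .
\]
Consequently,
\begin{equation}\label{liminf}
\liminf_{t\to T}\|\eps(t)\|^2\lesssim B_0^{1/2}\delta\ell+B_0^{-1/2}\delta^2 .
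\end{equation}
\end{lemma}

\begin{proof}
We consider only times at which $\|\eps\|\le2\delta$ and $\gamma\le\delta^5$.

\emph{Step 1: parameters at radius $B$.} Let $\zeta_B=B^{-1}W\psi(r/B)$. Direct computation gives
\begin{equation}\label{zeta}
\|\zeta_B\|\lesssim B^{-1},\qquad\|r\zeta_B\|_{L^2}+\|r^2\nabla\zeta_B\|_{L^2}\lesssim B^{1/2}.
\end{equation}
For $\mu>0$ define
\[
Z_B(f,\mu)=\mu^{-5/2}\int f(x)\,\zeta_B(x/\mu)\,dx .
\]
At infinity, $rW\to\sqrt3$ and $r\Lambda W\to-\sqrt3/2$. Hence, as $B\to\infty$,
\begin{equation}\label{limitZ}
Z_B(W,\mu)\to c_0\mu^{-1/2}\quad\text{in }C^1([\tfrac12,2]),\qquad c_0=12\pi\int_0^\infty\psi .
\end{equation}
By \eqref{zeta} and Hardy's inequality, $Z_B(\eps,\cdot)=O(B^{1/2}\delta)$ in $C^1([\frac12,2])$.

Let $B_*\le B\le2\delta^{-3/2}$ with $B_*$ large. Then $B^{1/2}\delta\lesssim\delta^{1/4}$ is small. So the equation $|Z_B(W+\eps,\mu)|=Z_B(W,1)$ has a unique root $\mu\in[\frac12,2]$, and this root is nondegenerate. Put $\lambda_B=\mu\lambda$ and $\theta_B=\theta+\arg Z_B(W+\eps,\mu)$. These functions are $C^1$ in $t$ and satisfy
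\begin{gather}
Z_B(w(t),\lambda_B)=e^{i\theta_B}Z_B(W,1),\label{defB}\\
|\lambda_B/\lambda-1|+|\theta_B-\theta|\lesssim B^{1/2}\delta .\label{close}
\end{gather}

Since $W$ is stationary, $\|\partial_tw\|_{\dot H^{-1}}\lesssim\delta$. By \eqref{zeta},
\[
|Z_B(\partial_tw,\lambda_B)|\lesssim\lambda^{-2}\delta/B .
\]
Differentiate \eqref{defB} and multiply by $e^{-i\theta_B}$. The coefficient of $\dot\lambda_B/\lambda_B$ is close to $-c_0/2$, and that of $\dot\theta_B$ is close to $ic_0$. Therefore
\begin{equation}\label{slow}
\lambda^2\bigl(|\dot\lambda_B/\lambda_B|+|\dot\theta_B|\bigr)\lesssim\delta/B .
\end{equation}

\emph{Step 2: comparison of consecutive radii.} Any two pairs of parameters satisfy
\begin{equation}\label{area}
\lambda_1^2\dot\theta_1-\lambda_2^2\dot\theta_2
=\frac d{dt}\bigl[\lambda_1^2(\theta_1-\theta_2)\bigr]-2\lambda_1\dot\lambda_1(\theta_1-\theta_2)+(\lambda_1^2-\lambda_2^2)\dot\theta_2 .
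\end{equation}
For our pairs the bracket is $O(\lambda^2)=o(\tau)$, so the average of its derivative tends to zero.

Take first $(\lambda_B,\theta_B)$ and $(\lambda_{2B},\theta_{2B})$. By \eqref{close} and \eqref{slow}, the last two terms of \eqref{area} are $O(B^{-1/2}\delta^2)$. Next take $(\lambda,\theta)$ and $(\lambda_{B_0},\theta_{B_0})$. Using \eqref{mod} as well, these terms are
\[
O\bigl(B_0^{1/2}\delta\|\eps\|_\loc+B_0^{-1/2}\delta^2\bigr).
\]
Choose $A=2^jB_0\in[\delta^{-3/2},2\delta^{-3/2}]$. By \eqref{slow},
\[
|\lambda_A^2\dot\theta_A|\lesssim\delta^{5/2}\le B_0^{-1/2}\delta^2 .
\]
Summing \eqref{area} over the initial comparison and over $B=B_0,2B_0,\dots,A/2$ proves the first assertion.

To get \eqref{liminf}, average \eqref{Ktheta} over $J_t$ and use Proposition \ref{rad}(iv).
\end{proof}

\subsection{The linearized flow}

\begin{lemma}\label{linear}
There is a function $\beta(S)$, tending to zero as $S\to\infty$, with the following property. Let $e:\R\to\dot H^1$ be weakly continuous, with $\|e(s)\|\le1$ and $(e(s),W^3)=0$. Suppose that $e_s=\mathcal Le+n(s)$ in distributions, where $n\in L^\infty(\R;\mathcal N)$. Then
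\[
Q(e(0))\gtrsim\|e(0)\|^2,\qquad\frac1S\int_0^S\|e(s)\|_\loc\,ds\le\beta(S).
\]
\end{lemma}

\begin{proof}
Multiplication by $W^4$ is bounded on $\dot H^1$. So $\mathcal L$ is a bounded perturbation of $i\Delta$ and generates a strongly continuous group $U(s)$ on $\dot H^1$. This group fixes $\mathcal N$ pointwise. It preserves $Q$, as one checks by differentiating on the domain of $\mathcal L$. Duhamel's formula gives $e(s)-U(s)e(0)\in\mathcal N$. Hence
\[
Q(e(s),\mathcal Y_\pm)=e^{\mp e_0s}Q(e(0),\mathcal Y_\pm).
\]
The left side is bounded on $\R$. Thus $e(s)$ lies in the invariant space
\[
X=\{f\in\dot H^1:Q(f,\mathcal Y_\pm)=0\}.
\]

By Lemma \ref{facts}(iii), $Q$ makes $X/\mathcal N$ a Hilbert space whose norm is equivalent to the quotient norm. The group acts on it by isometries. The projection $\Pi$ along $\mathcal N$ onto $\{f:(f,W^3)=0\}$ is bounded from $X/\mathcal N$ to $\dot H^1$. Since $e=\Pi e$, the first assertion follows.

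The operator $\mathcal K=(1+r)^{-5/4}\Pi$ is compact from $X/\mathcal N$ to $L^2$. By Proposition \ref{noeig}, the unitary group $U$ on the complexification of $X/\mathcal N$ has no eigenvectors. In this situation the RAGE theorem \cite[Section 5.4]{CFKS} states that
\[
\frac1S\int_0^SU(s)^*\mathcal K^*\mathcal K\,U(s)\,ds\to0
\]
in operator norm. The second assertion follows by Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Proposition \ref{core}}
Suppose that there are solutions $u_j$ with $0<\delta_j\to0$. We view each $\eps_j$ as a function of its own time $s$. Choose $\sigma_j$ so that, for $s\ge\sigma_j-j$,
\[
\|\eps_j\|\le(1+j^{-1})\delta_j,\qquad\gamma_j+|E(w_j)-E_{*,j}|\le\delta_j^3 .
\]

\emph{Step 1: linearization.} Given any $s_j\ge\sigma_j$, put $e_j(s)=\eps_j(s_j+s)/\delta_j$. By \eqref{mod}, the coefficients $\theta_s$ and $\lambda_s/\lambda$ in \eqref{epseq} are $O(\delta_j)$. Pair \eqref{epseq} with a fixed test function and divide by $\delta_j$. All terms are then $O(\delta_j)$, except the time derivative, $\mathcal Le_j$, and a bounded term with values in $\mathcal N$. By the Arzel\`a--Ascoli theorem, a subsequence satisfies $e_j(s)\rightharpoonup e(s)$ for every $s$, where $e$ is as in Lemma \ref{linear}. In particular $\|e_j(s)\|_\loc\to\|e(s)\|_\loc$.

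\emph{Step 2: $\ell_j=o(\delta_j)$.} Fix $S$. Step 1 and dominated convergence give
\[
\limsup_{j\to\infty}\frac{m_j}{\delta_j}\le\beta(S),\qquad
m_j:=\sup_{s\ge\sigma_j}\frac1S\int_s^{s+S}\|\eps_j\|_\loc\,ds' .
\]
For large $j$, \eqref{mod} shows that $\lambda_j^2$ varies by a factor of at most $2$ on each $s$-interval of length $S$. The $t$-average of $\|\eps_j\|_\loc$ on such an interval is therefore at most $2m_j$. By \eqref{scale}, its $t$-length is $o(\tau)$ as $t\to T_j$. Covering $J_t$ by consecutive intervals of this kind gives $\ell_j\le2m_j$. Letting $S\to\infty$ proves the claim.

\emph{Step 3: the energy.} In \eqref{liminf}, let $j\to\infty$ and then $B_0\to\infty$. This gives
\[
\liminf_{t\to T_j}\|\eps_j(t)\|^2=o(\delta_j^2).
\]
For each $j$ the energy $E(w_j(t))=E(W)+O(\|\eps_j\|^2)$ converges to $E_{*,j}$. Hence $E_{*,j}-E(W)=o(\delta_j^2)$.

Now choose $s_j\ge\sigma_j$ with $\|e_j(0)\|\to1$. The expansion of the energy gives $Q(e_j(0))\to0$. The form $Q(f)-\frac12\|f\|^2$ is weakly continuous, so the limit in Step 1 satisfies
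\[
Q(e(0))+\tfrac12\bigl(1-\|e(0)\|^2\bigr)=0 .
\]
This is impossible, because $Q(e(0))\gtrsim\|e(0)\|^2$ and $\|e(0)\|\le1$. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

Fix $\delta$ so small that Proposition \ref{noreturn} applies, and that Lemma \ref{static} gives $\|\eps\|\le\delta_*$ whenever $|K|\le\delta$ and $|E-E(W)|\le\delta^2$. Let $\kappa$ be given by Proposition \ref{noreturn}, and set $\eta_0=\kappa^2/2$.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By Proposition \ref{rad}(iv), there are $t_n\to T$ with $K(w(t_n))\to0$. By \eqref{K},
\begin{equation}\label{3E}
\lim\|w(t_n)\|^2=\lim\|w(t_n)\|_{L^6}^6=3E_* .
\end{equation}
The sharp Sobolev inequality then forces $E_*=0$ or $E_*\ge E(W)$.

Let $E_*=0$. There is $c>0$ such that $E(f)\ge\frac14\|f\|^2$ when $\|f\|\le c$. Since $\|w(t_n)\|\to0$ and $E(w(t))\to0$, continuity gives $\|w(t)\|\to0$. If $T$ were finite, $u(t)$ would converge in $\dot H^1$, and the local theory would extend $u$ past $T$. So $T=\infty$ and $u$ scatters.

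Let $E(W)\le E_*<E(W)+\eta_0$. Near $T$ we have $|E(w)-E(W)|+\gamma\le\kappa^2$, and $|K(w(t_n))|<\kappa$ for large $n$. Every sufficiently late time with $|K(w)|>\kappa$ therefore lies in an interval to which Proposition \ref{noreturn} applies. Hence $|K(w)|\le\delta$, and so $\|\eps\|\le\delta_*$, for all $t$ near $T$. Proposition \ref{core} gives $\eps(t)\to0$, and thus $E_*=E(W)$. Together with \eqref{scale}, this is \eqref{res1} or \eqref{res2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
The solution is bounded, and the derivation of \eqref{3E} did not use the size of $E_*$. By Proposition \ref{rad}(ii),
\[
3E_*\le\limsup\|u(t)\|^2<3E(W)+\eta_0 .
\]
Theorem \ref{thm:gap} applies, and its first alternative is excluded because $T<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By Theorem \ref{known}(i) we may assume that $E(u)\ge E(W)$. By \cite[Lemma 4.2]{MMYZZ}, no radial solution on a half-line $[t_0,\infty)$ satisfies $K(u(t))\le-c$ throughout for a fixed $c>0$. So there are $t_n\uparrow\infty$ with $K(u(t_n))>-\kappa$. Proposition \ref{noreturn}, applied to $u$ with $G=0$, gives $K(u(t))\ge-\delta$ for all $t\ge t_1$. By \eqref{K}, $u$ is bounded. Since $E_*\le E(u)$, Theorem \ref{thm:gap} applies.
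\end{proof}

\appendix

\section{Absence of embedded eigenvalues}\label{app}

\begin{proposition}\label{noeig}
Let $\omega\in\R$. Let $a,b\in\dot H^1$ be radial and complex-valued, and suppose that
\[
L_-b=i\omega a+c_1\Lambda W,\qquad-L_+a=i\omega b+c_2W
\]
for some constants $c_1,c_2$. Then $a$ is a multiple of $\Lambda W$ and $b$ is a multiple of $W$. In particular, $U$ has no eigenvectors in the complexification of $X/\mathcal N$.
\end{proposition}

\begin{proof}
The last statement follows from the first by differentiating $U(s)f=e^{i\omega s}f$ modulo $\mathcal N$.

Let $\omega=0$. By \eqref{zeta} and \eqref{limitZ}, neither $W$ nor $\Lambda W$ belongs to $\dot H^{-1}$. Hence $c_1=c_2=0$. The claim follows because each of the two radial equations has a one-dimensional space of regular solutions.

Let $\omega\ne0$. Adding multiples of $\Lambda W$ to $a$ and of $W$ to $b$, we may assume that $c_1=c_2=0$. We must show that $a=b=0$. Replace $b$ by $\pm ib$ and take real or imaginary parts. It then suffices to exclude a nonzero real solution of
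\begin{equation}\label{sys}
L_+a=-\omega b,\qquad L_-b=-\omega a,\qquad\omega>0 .
\end{equation}

Such a solution is smooth, and $(A,B)=(ra,rb)$ satisfies
\[
A''=\omega B-5W^4A,\qquad B''=\omega A-W^4B,\qquad A',B'\in L^2(0,\infty).
\]
This is an integrable perturbation of a constant-coefficient system with distinct characteristic roots. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, it has a basis of solutions asymptotic, together with their derivatives, to $e^{\pm\sqrt\omega r}(1,1)$ and $e^{\pm i\sqrt\omega r}(1,-1)$. Only the decaying one is compatible with $A',B'\in L^2$. After a change of sign, $a$ and $b$ are thus positive for large $r$ and decay exponentially.

For $L=L_\pm$, an exponentially decaying $f$ and a smooth $g$ bounded with its derivative, we have
\begin{equation}\label{green}
\int_\rho^\infty(gLf-fLg)\,r^2dr=\rho^2(gf'-fg')(\rho).
\end{equation}
Put $I(\rho)=\int_\rho^\infty Wa\,r^2dr$. Taking $L=L_-$, $f=b$ and $g=W$ gives
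\[
-\omega I(\rho)=\rho^2W^2\,(b/W)'(\rho).
\]
In particular $I(0)=0$. Let $r_0\ge0$ be the largest zero of $I$. On $(r_0,\infty)$ we have $I>0$, so $b/W$ decreases to zero and $b>0$. Also $I'(r_0)\ge0$, that is,
\begin{equation}\label{sign}
r_0^2\,a(r_0)\le0 .
\end{equation}

Suppose that $r_0\ge\sqrt3$. By \eqref{sign}, the largest zero $r_1$ of $a$ satisfies $r_1\ge r_0$, and $a'(r_1)\ge0$. The function $g=-zW$ is positive on $(r_1,\infty)$, and $L_+g=0$. Then \eqref{green} and \eqref{sys} give
\[
0>-\omega\int_{r_1}^\infty gb\,r^2dr=r_1^2\,g(r_1)a'(r_1)\ge0,
\]
which is absurd.

Hence $r_0<\sqrt3$, and $z_0:=z(r_0)>0$. Take $g=(z_0-z)W$. It is positive on $(r_0,\infty)$, with $g(r_0)=0$ and $g'(r_0)\ge0$. By \eqref{alg}, $L_+g=-4z_0W^5$. Now \eqref{green} and \eqref{sign} give
\[
-\omega\int_{r_0}^\infty gb\,r^2dr+4z_0\int_{r_0}^\infty W^5a\,r^2dr=-r_0^2\,a(r_0)g'(r_0)\ge0 .
\]
The first term on the left is negative. So is the second, since
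\[
\int_{r_0}^\infty W^5a\,r^2dr=-\int_{r_0}^\infty W^4I'\,dr=\int_{r_0}^\infty(W^4)'I\,dr<0 .
\]
Thus \eqref{sys} has no nonzero solution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CW} M. Chen and H. Wang, \emph{Dynamics of subcritical threshold solutions for the three-dimensional energy-critical NLS.} Preprint, arXiv:2611.09185.

\bibitem{CH} P. Chung and D. Han, \emph{Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation.} Preprint, arXiv:2610.10658.

\bibitem{CL} E. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations.} McGraw-Hill, 1955.

\bibitem{CFKS} H. Cycon, R. Froese, W. Kirsch, and B. Simon, \emph{Schr\"odinger Operators with Application to Quantum Mechanics and Global Geometry.} Springer, 1987.

\bibitem{DKM1} T. Duyckaerts, C. Kenig, and F. Merle, \emph{Universality of blow-up profile for small radial type II blow-up solutions of the energy-critical wave equation.} J. Eur. Math. Soc. \textbf{13} (2011), 533--599.

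\bibitem{DKM2} T. Duyckaerts, C. Kenig, and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation.} Camb. J. Math. \textbf{1} (2013), 75--144.

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS.} Geom. Funct. Anal. \textbf{18} (2009), 1787--1840.

\bibitem{Enss} V. Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering. I.} Comm. Math. Phys. \textbf{61} (1978), 285--291.

\bibitem{GNT} S. Gustafson, K. Nakanishi, and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$.} Comm. Math. Phys. \textbf{300} (2010), 205--242.

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case.} Ann. PDE \textbf{9} (2023).

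\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case.} Invent. Math. \textbf{166} (2006), 645--675.

\bibitem{LY} D. Li and K. Yang, \emph{The linearized cubic NLS has no embedded eigenvalue.} Preprint, 2025.

\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, part 1.} Rev. Mat. Iberoam. \textbf{1} (1985), 145--201.

\bibitem{MMYZZ} Z. Ma, C. Miao, K. Yang, X. Zhang, and J. Zheng, \emph{Threshold and below-threshold dynamics for the energy-critical NLS: the higher-kinetic-energy regime.} Preprint, arXiv:2610.22447.

\bibitem{MM} Y. Martel and F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation.} J. Math. Pures Appl. \textbf{79} (2000), 339--425.

\bibitem{MR} F. Merle and P. Rapha\"el, \emph{Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations.} Amer. J. Math. \textbf{130} (2008), 945--978.

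\bibitem{NR} K. Nakanishi and T. Roy, \emph{Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data.} Commun. Pure Appl. Anal. \textbf{15} (2016), 2023--2058.

\bibitem{OP} C. Ortoleva and G. Perelman, \emph{Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$.} St. Petersburg Math. J. \textbf{25} (2014), 271--294.

\bibitem{Sch} T. Schmid, \emph{Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation.} Preprint, 2023.

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Scattering below the ground state for the three-dimensional focusing energy-critical NLS.} Preprint, arXiv:2609.30228.

\bibitem{Tao} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation.} Dyn. Partial Differ. Equ. \textbf{1} (2004), 1--48.

\end{thebibliography}
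\end{document}
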